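# Random Cayley graphs of finite simple groups of Lie type are expanders, uniformly in the rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there are absolute constants $r$ and $\varepsilon>0$ such that $r$ random elements of any finite simple group of Lie type give a Cayley graph with spectral gap at least $\varepsilon$, with probability tending to 1. Neither the rank nor the field is restricted. The main new idea is to run one random word in two generating tuples that differ by an element of small rank. We also prove that, for fixed $q$, two random elements of $\mathrm{GL}_N(q)$ give an expander on the nonzero vectors. This answers a question of Ernst-West, Puder and Seidel.

## 1. Introduction

Ernst-West, Puder and Seidel [EPS, §7] explain that their study of word measures on $\mathrm{GL}_N(q)$ was partly motivated by expansion as $N\to\infty$. They ask whether two random elements have a uniform spectral gap on $\mathbb F_q^N\setminus\{0\}$. Behind this lies a central problem about expansion in groups [Lu, §2.7]: are random bounded-degree Cayley graphs of finite simple groups expanders?

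The best previous results known to us are the following.

* In any finite group $G$, $O(\log|G|)$ random elements give an expander (Alon and Roichman [AR]).
* In bounded rank two random elements suffice, with a gap depending on the rank. This is due to Bourgain and Gamburd [BG] for $\mathrm{SL}_2(p)$, and to Breuillard, Green, Guralnick and Tao [BGGT] in general. Becker and Breuillard [BB] recently strengthened it, again in bounded rank.
* In unbounded rank there are specially constructed expanding sets of bounded size (Kassabov, Lubotzky and Nikolov [KLN]).
* For classical groups of large dimension $N$, Eberhard and Jezernik [EJ] proved that $q^C$ random elements give expanding Schreier graphs on vectors, and a Cayley graph of diameter at most $q^2N^C$. Three random elements of $\mathrm{SL}$, $\mathrm{SU}$ or $\mathrm{Sp}$ give diameter $N^{O(\log q)}$ [Eb].

Expansion of random bounded-degree Cayley graphs remained open in unbounded rank, even for $\mathrm{SL}_N(2)$.

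**Theorem A.** *There are absolute constants $r\in\mathbb N$ and $\varepsilon>0$ with the following property. Let $G$ be a finite simple group of Lie type, and let $g_1,\dots,g_r\in G$ be independent and uniform. With probability tending to $1$ as $|G|\to\infty$, every nontrivial irreducible unitary representation $\pi$ of $G$ satisfies*
$$\Big\|\frac1{2r}\sum_{i=1}^r\big(\pi(g_i)+\pi(g_i)^{-1}\big)\Big\|\le1-\varepsilon .$$

Thus the Cayley graph and all its Schreier quotients are expanders. In particular, the diameter and the mixing time are $O(\log|G|)$ with an absolute implied constant, which is the optimal order. For classical groups of large dimension $N$ over $\mathbb F_q$, the proof gives failure probability at most $(2^Nq)^{-c}$.

For the action considered in [EPS], two generators suffice.

**Theorem B.** *For every prime power $q$ there is $\varepsilon(q)>0$ such that the Schreier graph of two independent uniform elements of $\mathrm{GL}_N(q)$ on $\mathbb F_q^N\setminus\{0\}$ has normalized second eigenvalue at most $1-\varepsilon(q)$, with probability tending to $1$ as $N\to\infty$.*

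Our constant $r$ is very large. We do not obtain $r=2$ in Theorem A, we do not treat alternating groups, and we do not show that the gap in Theorem B is optimal.

### The idea

The usual estimates for word measures reveal random matrices one vector at a time. They stop working after about $N$ steps, whereas a Cayley graph requires words of length about $N^2\log q$.

Instead we compare two tuples $(S,b)$ and $(S,b\tau)$, where $\tau-1$ has a suitably chosen small rank. Let $w$ and $w'$ be the values of one random word in these tuples. We cannot control either value separately. However, $w^{-1}w'$ is a product of conjugates of $\tau^{\pm1}$, and its rank distance from the scalars can be controlled using only the action of $S$ on single vectors. So at least one of $w,w'$ has small character ratios.

It follows that $(S,b)$ and $(S,b\tau)$ cannot *both* have many almost invariant vectors. Letting $\tau$ range over a subgroup, we find that almost every $b$ has few of them. Boundedly many further generators then remove these vectors altogether.

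Revealing trajectories is the method of Broder and Shamir [BS], as used in [EJ, EPS]. Products of conjugates of small-support elements are central to [HSZ, LT]. Our last step uses quasirandomness, in the spirit of [Go]. In large rank we use neither product theorems nor property (T).

## 2. Preliminaries

Until the end of the proof of Theorem A, $G$ is one of $\mathrm{SL}_N(q)$, $\mathrm{SU}_N(q)$, $\mathrm{Sp}_N(q)$, $\Omega_N^{\pm}(q)$, or $\Omega_N(q)$ with $Nq$ odd. It acts on the right on $V=\mathbb F_Q^N$, where $Q=q^2$ in the unitary case and $Q=q$ otherwise. We assume throughout that $N$ exceeds a sufficiently large absolute constant. All estimates are uniform in $Q$.

Put
$$\ell(g)=\min_{\lambda\in\mathbb F_Q^\times}\operatorname{rank}(g-\lambda).$$
Then $\ell(g^{-1})=\ell(g)$ and $\ell(gh)\le\ell(g)+\ell(h)$. We use three published facts.

**(F1)** (Larsen and Tiep [LT, Theorem A and §§5–6].) There is an absolute $\gamma\in(0,1)$ such that, for all irreducible characters $\chi$ and all $g\in G$,
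$$|\chi(g)|/\chi(1)\le\chi(1)^{-\gamma\ell(g)/N}.$$
Their bound uses the codimension of the largest eigenspace over $\overline{\mathbb F}_Q$. This is at least $\ell(g)/2$, since an eigenspace of dimension greater than $N/2$ has its eigenvalue in $\mathbb F_Q$.

**(F2)** Every nontrivial irreducible representation has degree $d$ with $Q^{N/3}\le d\le Q^{N^2}$ [LS]. There are at most $28Q^N$ irreducible representations [FG].

**(F3)** If $U\le V$ has dimension $j\le N/4$ and $v\notin U$, then the orbit of $v$ under the pointwise stabilizer of $U$ has at least $Q^{N-j-3}$ elements. This is [LT, Lemma 2.4], allowing a factor $2$ for the passage from $\mathrm{SO}$ to $\Omega$.

**Queries.** We may reveal a uniform $g\in G$ by adaptively asking for values $vg^{\pm1}$. At each stage $g$ is known on a subspace $U$, the inverse is known on $Ug$, and $g$ is uniform subject to this information. A query is *free* if its input is outside the known domain of the map being queried. By (F3):

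$$\text{after at most }j\le N/4\text{ queries, a free query has any given answer with probability}\le Q^{j+3-N}.\tag{1}$$

**A subgroup.** Let $k_0=\lfloor N/5\rfloor$. Write $V=W\oplus W'\oplus V_0$ with $\dim W=\dim W'=2k_0$. When there is a form, take $W,W'$ totally singular and in duality, and take $V_0=(W\oplus W')^\perp$. Then $\mathrm{SL}_{2k_0}(Q)$ embeds in $G$. It acts naturally on $W$, dually on $W'$ (conjugate-dually in the unitary case), and trivially on $V_0$. The embedding doubles $\operatorname{rank}(g-1)$.

**Spectral density.** For a tuple $S$ of unitary operators, put $\Delta_S=\sum_{s\in S}(2-s-s^{-1})$, so that
$$\langle\Delta_Sf,f\rangle=\sum_{s\in S}\|sf-f\|^2.$$
For a tuple $S$ in $G$ and a representation $\pi$, let $\delta_\pi(S;\eta)$ be the proportion of the eigenvalues of $\Delta_{\pi(S)}$ that lie in $[0,\eta]$.

The next lemma detects almost invariant vectors using words in which one generator occurs only at prescribed, widely spaced times.

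**Lemma 1.** *Let $S$ consist of at most four unitary operators on a finite-dimensional space, and let $b$ be another. Put*
$$X=(1-\Delta_S/16)^L,\qquad B=(b+b^{-1})/2 .$$
*Suppose $\Delta_{(S,b)}$ has $D$ eigenvalues in $[0,\eta]$, where $0<\eta\le1/100$. Then for even $n\ge 2$,*
$$\operatorname{tr}(BX)^n\ge D\,\big(\tfrac12e^{-13\eta L}\big)^n .$$

*Proof.* Note that $X\ge0$. Let $E$ be the span of the $D$ eigenvectors, and let $\Pi$ be the spectral projection of $\Delta_S$ for $[0,100\eta]$. A unit vector $f\in E$ has $\|f-\Pi f\|\le0.1$ and $\|bf-f\|\le0.1$. So $g=\Pi f$ has $\|g\|\ge0.9$ and $\|bg-g\|\le0.3$. Hence $\dim \Pi E=D$, and on $\Pi E$,
$$\langle Bg,g\rangle=\|g\|^2-\tfrac12\|bg-g\|^2\ge\tfrac12\|g\|^2 .$$

On the range of $\Pi$ we have $X\ge\theta:=e^{-13\eta L}$. Therefore the quadratic form of the self-adjoint operator $H=X^{1/2}BX^{1/2}$ is at least $\theta/2$ on unit vectors of the $D$-dimensional space $X^{-1/2}\Pi E$. By the min-max principle, $H$ has $D$ eigenvalues that are at least $\theta/2$. Finally, $\operatorname{tr}(BX)^n=\operatorname{tr}H^n$ and $n$ is even. ∎

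## 3. Short words are far from scalars

Set
$$\rho=4+\Big\lfloor\frac{\log_2Q}{200}\Big\rfloor,\qquad K=2^\rho,\qquad m=4\rho .$$
A *short word* is a reduced word of length at most $m$ in three letters and their inverses. There are at most $7^m\le7^{16}Q^{0.06}$ short words.

**Lemma 2.** *For uniform $a=(a_1,a_2,a_3)\in G^3$, with probability at least $1-(2^NQ)^{-1/8}$, every nonempty short word $h$ has $\ell(h(a))\ge N/20$.*

*Proof.* Fix such an $h$.

*Case 1: $Q\le2^N$.* Here $m\le16+N/50$. Choose a uniform nonzero vector $v$ and reveal its trajectory along $h$. As long as the trajectory is linearly independent, the next query is free, because $h$ is reduced. By (1),
$$\Pr\big(vh(a)\in\langle v\rangle\big)\le mQ^{2m+3-N}.$$
If $\ell(h(a))<N/20$, then at least a proportion $Q^{-N/20-1}$ of the nonzero vectors are eigenvectors. Summing over $h$, the failure probability is at most
$$7^m\,m\,Q^{2m+4-19N/20}\le Q^{-N/2}.$$

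*Case 2: $Q>2^N$.* Let $\mathcal G$ be the set of $a\in G^3$ such that
$$\operatorname{rank}\big(h(a)C-Ch(a)\big)\ge k_0\quad\text{for some }C\in\operatorname{End}(V).$$
This rank is at most $2\ell(h(a))$. So $\ell(h(a))\ge N/20$ on $\mathcal G$.

We first show that $\mathcal G$ is nonempty. In $\mathrm{SL}_2(\mathbb F_q[t])$, evaluate $h$ at the three matrices $(1+t^iE_{12})(1+t^iE_{21})$, $i=1,2,3$. After merging adjacent factors of the same kind, we get a nonempty product $\prod_l(1+f_lE_l)$. Here the $f_l$ are nonconstant and the $E_l$ alternate between $E_{12}$ and $E_{21}$. The leading coefficient of this product is a nonzero multiple of a matrix unit, and its degree is at most $6m<q$. So it is nonscalar for some $t\in\mathbb F_q$, and then fails to commute with some $2\times2$ matrix $C_0$. Embed $\mathrm{SL}_2(q)$ diagonally in $\mathrm{SL}_{2k_0}(Q)\le G$, and take $C=C_0^{\oplus k_0}$ on $W$ and $C=0$ on $W'\oplus V_0$. This gives a point of $\mathcal G$.

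Next we show that $\mathcal G$ is almost everything. A transvection subgroup of $\mathrm{SL}_{2k_0}(Q)$ gives a subgroup $\{1+tE:t\in\mathbb F_q\}\le G$ with $E^2=0$ and $\operatorname{rank}E=2$. Consider the symmetric Markov chain on $G^3$ given by
$$a_i\mapsto a_i\,g_i^{-1}(1+t_iE)g_i\qquad(i=1,2,3),$$
with all $g_i\in G$ and $t_i\in\mathbb F_q$ independent and uniform. Its step distribution is conjugation invariant. By (F1) and (F2), its nontrivial eigenvalues have absolute value at most $1/q+Q^{-2\gamma/3}\le1/2$.

Start at $a\in\mathcal G$, and fix a witness $C$ and the $g_i$. Some $k_0\times k_0$ minor of the commutator is a polynomial in $t_1,t_2,t_3$ of degree at most $mN$ that is nonzero at the origin. By the Schwartz–Zippel lemma, the chain leaves $\mathcal G$ with probability at most $mN/q$. If $p>0$ is the density of $\mathcal G$, the spectral gap gives
$$\tfrac12p(1-p)\le p\,mN/q .$$
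Thus $1-p\le2mN/q$. Since $N<\log_2Q$, the sum over $h$ is at most $2mN7^m/q\le Q^{-1/4}$.

In both cases the failure probability is at most $(2^NQ)^{-1/8}$. ∎

## 4. Four generators diffuse most vectors

Fix $\kappa=10^{-7}$ and $L=\lceil N\ln Q\rceil$. For $S=(a_1,a_2,a_3,a_4)$, consider the walk that stays put with probability $1/2$ and takes each step $a_i^{\pm1}$ with probability $1/16$. Its transition operator is $1-\Delta_S/16$. Let $\nu$ be its law on $G$ after $L$ steps. Call $v\in V$ *diffuse* if
$$\Pr_{x\sim\nu}(vx=u)\le Q^{-\kappa N}\qquad\text{for every }u\in V .$$

**Proposition 3.** *With probability at least $1-(2^NQ)^{-1/8}-2Q^{-N/75}$ over $S$, all but at most $Q^{(1-\kappa)N}$ vectors are diffuse.*

*Proof.* Fix $a_1,a_2,a_3$ satisfying Lemma 2, and identify short words with their values. Only $a_4$ is now random. Put $n_0=\lfloor N/10^4\rfloor$.

A word is *admissible* if it is a nonempty short word, or if it has the form
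$$a_4^{e_1}h_1\cdots a_4^{e_j}h_j,\qquad1\le j\le2n_0,\quad e_i=\pm1,\tag{2}$$
where the $h_i$ are short, and $h_i$ is nonempty whenever $i<j$ and $e_{i+1}=-e_i$. A vector is *bad* if an admissible word fixes it, and *good* otherwise.

**Step 1: few vectors are bad.** Fix $v\ne0$ and a word (2). Put
$$u_1=v,\qquad z_i=u_ia_4^{e_i},\qquad u_{i+1}=z_ih_i,\qquad U_i=\langle u_1,z_1,\dots,z_{i-1},u_i\rangle .$$
If $h_i$ is empty, say that step $i$ succeeds when $u_{i+1}\notin U_i$. If $h_i$ is nonempty, say that it succeeds when $u_{i+1}\notin U_i+\langle z_i\rangle$.

If all earlier steps succeed, then query $i$ is free, by admissibility. Failure at step $i$ requires $z_i\in U_i$ in the first case, and $z_i(h_i-\lambda)\in U_i$ for some $\lambda\in\mathbb F_Q$ in the second. By Lemma 2, at most $Q^{1+4n_0+19N/20}$ values of $z_i$ cause failure. If every step succeeds, the word does not fix $v$. So by (1), the word fixes $v$ with probability at most $2n_0Q^{6n_0+4-N/20}$.

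Since $2\cdot7^m\le Q^{50}$, there are at most $2Q^{100n_0}$ words (2). The nonempty short words together fix at most $Q^{50+19N/20}$ vectors. Hence the expected number of bad vectors is at most $2Q^{N-N/30}$. With probability at least $1-2Q^{-N/75}$, there are at most $Q^{N-N/50}$ of them. Assume this from now on.

**Step 2: small sets of good vectors expand.** Consider the $8$-regular Schreier graph of $S$ on $V$, and put $R=Q^{n_0/200}$. We claim that every set $A$ of at most $R$ good vectors has at least $|A|/6$ boundary edges.

Suppose not. Colour the edges labelled $a_1,a_2,a_3$ blue. There are at least $(3-\frac16)|A|$ blue edges inside $A$. Repeatedly delete vertices whose blue degree in the remaining set is at most two. Let $A'$ be what remains. Counting blue edges gives
$$(3-\tfrac16)|A|\le2|A\setminus A'|+3|A'|,$$
so $|A\setminus A'|\le|A|/6$. Therefore $A'$ contains at least $|A|-|A|/6-2|A|/6=|A|/2$ edges labelled $a_4$.

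The blue graph on $A'$ has minimum degree at least three and no cycle of length at most $4\rho$. So its balls of radius $\rho$ have at least $K$ vertices. Choose a maximal set of centres at pairwise distance greater than $2\rho$ in this graph, and assign each vertex to a nearest centre. This partitions $A'$ into clusters of size at least $K$. Any two vertices in a cluster are joined by a short word.

Contract the clusters and keep only the $a_4$-edges. The resulting multigraph has at most $|A|/K$ vertices and at least $|A|/2$ edges. It therefore has a nonempty subgraph of minimum degree at least $K/2$. This subgraph has fewer than $R\le(K/2-1)^{n_0}$ vertices, so it contains a cycle of length at most $2n_0$. Loops and pairs of parallel edges count as cycles.

Join consecutive edges of this cycle by short words inside the clusters. The edges are distinct, so the resulting word is admissible. It fixes a vector of $A$, which is a contradiction.

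**Step 3: diffusion.** This is the standard Cheeger–Nash argument. Let $g\ge0$ be supported on at most $R$ good vectors. Applying Step 2 to the level sets of $g^2$, and then Cauchy–Schwarz, gives
$$\tfrac16\|g\|_2^2\le\sum_{\text{edges }uv}|g(u)^2-g(v)^2|\le4\|g\|_2\,\langle\Delta_Sg,g\rangle^{1/2}.$$
Now let $f\ge0$ be supported on good vectors, with $\|f\|_1\le1$. The function $g=(f-1/R)_+$ has support of size at most $R$, and $\|g\|_2^2\ge\|f\|_2^2-2/R$. Hence
$$\tfrac1{16}\langle\Delta_Sf,f\rangle\ge\tfrac1{16}\langle\Delta_Sg,g\rangle\ge10^{-4}\big(\|f\|_2^2-2/R\big).$$

Let $f_t$ be the sub-probability distribution at time $t$ of the walk started at $v$ and killed at bad vectors. Since $0\le1-\Delta_S/16\le1$,
$$\|f_{t+1}\|_2^2\le\|f_t\|_2^2-10^{-4}\big(\|f_t\|_2^2-2/R\big).$$
It follows that $\|f_L\|_\infty^2\le2/R+Q^{-N/10^4}$.

The unkilled walk preserves counting measure. So the probabilities of meeting a bad vector by time $L$, summed over all starting vectors, total at most $(L+1)Q^{N-N/50}$. This probability is therefore at most $Q^{-N/100}$, except for at most $(L+1)Q^{N-N/100}\le Q^{(1-\kappa)N}$ starting vectors. Every other $v$ satisfies
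$$\max_u\Pr_{x\sim\nu}(vx=u)\le\big(2/R+Q^{-N/10^4}\big)^{1/2}+Q^{-N/100}\le Q^{-\kappa N}.\qquad∎$$

The action of $G$ on the dual space $V^*$ is again the natural action of a classical group of the same type. So Proposition 3 also applies to $V^*$. Call $S$ *diffusing* if its conclusion holds for both $V$ and $V^*$.

## 5. Two copies of one word

**Proposition 4.** *There are absolute constants $\alpha,\varepsilon_0,c\in(0,1)$ with the following property. Let $S$ be diffusing and let $b\in G$ be uniform. With probability at least $1-Q^{-cN}$, every nontrivial irreducible representation $\pi$ satisfies*
$$\delta_\pi(S,b;\varepsilon_0)\le(\dim\pi)^{-\alpha}.$$

*Proof.* Put $\beta=\gamma\kappa/2000$ and $\varepsilon_0=\beta/200$. Let $M$ be the power of two with $\kappa N/20<M\le\kappa N/10$. We treat separately each scale
$$n\in\{2,4,8,\dots,M/2\},\qquad s=M/n .$$
Call $b$ *$n$-heavy* if some irreducible $\pi$ of degree at least $Q^{nN/6}$ has
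$$\delta_\pi(S,b;\varepsilon_0)>Q^{-\beta nN}.$$
We show that few elements are $n$-heavy.

**Step 1: the perturbations.** There is a subgroup $T\le G$ of order $Q^M$ with $\operatorname{rank}(\tau-1)=s$ for every $\tau\in T\setminus\{1\}$. To construct it, identify $\mathbb F_Q^{k_0}$ with the field $\mathbb F_{Q^{k_0}}$. Let $C_z$ be the matrix of multiplication by $z$, and let $J$ be a fixed $k_0\times k_0$ matrix of rank $s/2$. Take the matrices
$$\begin{pmatrix}1&JC_z\\0&1\end{pmatrix}\in\mathrm{SL}_{2k_0}(Q)\le G,$$
with $z$ ranging over an $M$-dimensional subspace.

Call $t\in G$ *diffuse* if all nonzero vectors in $V(t-1)$ and in $V^*(t-1)$ are diffuse. By (F3), every orbit of nonzero vectors has size at least $Q^{N-3}$. So a uniformly random conjugate of $T$ contains a non-diffuse element with probability at most
$$2Q^{2M+3-\kappa N}\le Q^{-\kappa N/2}.$$
Replace $T$ by a conjugate consisting of diffuse elements. Call $b$ *regular* if $bTb^{-1}$ also consists of diffuse elements. All but a proportion $Q^{-\kappa N/2}$ of the elements of $G$ are regular.

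**Step 2: the two copies separate.** Fix a regular $b$, and let $b'=b\tau$ with $1\ne\tau\in T$. Take independent $x_1,\dots,x_n\sim\nu$ and independent uniform signs $e_1,\dots,e_n$. Starting from $w_0=w_0'=1$, define
$$w_j=b^{e_j}x_jw_{j-1},\qquad w_j'=(b')^{e_j}x_jw_{j-1}',\qquad y_j=w_j^{-1}w_j' .$$
We claim that
$$\Pr\big(\ell(y_n)<M/2\big)\le2^nQ^{-\kappa nN/8}.\tag{3}$$

The element $t_j=b^{-e_j}(b')^{e_j}$ is either $\tau$ or $b\tau^{-1}b^{-1}$. So it is diffuse, and $\operatorname{rank}(t_j-1)=s$. We have
$$y_j=z_jy_{j-1},\qquad z_j=(x_jw_{j-1})^{-1}\,t_j\,(x_jw_{j-1}).$$
In particular $\operatorname{rank}(y_j-1)$ changes by at most $s$ at each step. Say that step $j$ succeeds if
$$V(z_j-1)\cap V(y_{j-1}^{-1}-1)=0\quad\text{and}\quad V^*(z_j-1)\cap V^*(y_{j-1}^{-1}-1)=0 .$$

A successful step increases the rank by exactly $s$. Indeed, $y_j-1$ has the same rank as $(z_j-1)-(y_{j-1}^{-1}-1)$. By the first condition, the kernel of this difference is the intersection of the two kernels. For any $g$, the annihilator of $\ker(g-1)$ is $V^*(g-1)$. So by the second condition, the codimensions of the two kernels add.

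Condition on the signs and on $x_1,\dots,x_{j-1}$. The first condition fails only if some nonzero $v\in V(t_j-1)$ satisfies
$$vx_j\in V(y_{j-1}^{-1}-1)\,w_{j-1}^{-1}.$$
The right side is a fixed subspace of dimension at most $(j-1)s$. There are fewer than $Q^s$ choices of $v$, and each is diffuse. The same argument applies in $V^*$. So the conditional probability of failure is at most $2Q^{js-\kappa N}\le Q^{-\kappa N/2}$.

The probability of at least $n/4$ failures is therefore at most $2^nQ^{-\kappa nN/8}$. With fewer failures,
$$M/2\le\operatorname{rank}(y_n-1)\le M .$$
For $\lambda\ne1$ we then have $\operatorname{rank}(y_n-\lambda)\ge N-M\ge M$. This proves (3).

**Step 3: $b$ and $b'$ are not both $n$-heavy.** Let $\pi,\pi'$ be irreducible representations with characters $\chi,\chi'$ and degrees $d,d'\ge Q^{nN/6}$. They need not be the same.

If $\ell(y_n)\ge M/2$, then one of $\ell(w_n),\ell(w_n')$ is at least $M/4\ge\kappa N/80$. By (F1) and (3),
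$$\mathbb E\,\frac{|\chi(w_n)\chi'(w_n')|}{dd'}\le Q^{-\gamma\kappa nN/480}+2^nQ^{-\kappa nN/8}\le Q^{-4\beta nN}.\tag{4}$$

For a lower bound, apply Lemma 1 to the four operators $\pi(a_i)\otimes\pi'(a_i)$, with fifth operator $\pi(b)\otimes\pi'(b')$. With $X$ and $B$ as in that lemma,
$$\operatorname{tr}(BX)^n=\mathbb E\,\chi(w_n)\chi'(w_n').$$
For any unitary operators $u,u'$,
$$\|(u\otimes u'-1)F\|\le\|((u-1)\otimes1)F\|+\|(1\otimes(u'-1))F\| .$$
So the operator $\Delta$ of these five unitaries is at most
$$2\big(\Delta_{\pi(S,b)}\otimes1+1\otimes\Delta_{\pi'(S,b')}\big).$$

Write $\delta=\delta_\pi(S,b;\varepsilon_0)$ and $\delta'=\delta_{\pi'}(S,b';\varepsilon_0)$. By the min-max principle, $\Delta$ has at least $\delta\delta'dd'$ eigenvalues in $[0,4\varepsilon_0]$. Since $L\le2N\ln Q$, Lemma 1 gives
$$\mathbb E\,\frac{\chi(w_n)\chi'(w_n')}{dd'}\ge\delta\delta'\,2^{-n}Q^{-104\varepsilon_0nN}\ge\delta\delta'\,Q^{-2\beta nN}.$$
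Comparing with (4), we get $\delta\delta'\le Q^{-2\beta nN}$. So $b$ and $b'$ are not both $n$-heavy.

**Step 4: conclusion.** Each left coset of $T$ contains at most one regular $n$-heavy element. A uniform $b$ is therefore $n$-heavy with probability at most $Q^{-M}+Q^{-\kappa N/2}$. There are fewer than $N$ scales. So with probability at least $1-Q^{-cN}$, the element $b$ is not heavy at any scale.

Take such a $b$, and let $\pi$ be nontrivial and irreducible of degree $d$. Let $n$ be the largest scale with $d\ge Q^{nN/6}$. It exists, since $n=2$ qualifies by (F2). Either $d<Q^{nN/3}$, or $n=M/2\ge\kappa N/40$. In both cases $d\le Q^{40nN/\kappa}$. Hence
$$\delta_\pi(S,b;\varepsilon_0)\le Q^{-\beta nN}\le d^{-\alpha},\qquad\alpha=\beta\kappa/40 .\qquad∎$$

## 6. Proof of Theorem A

Fix $(S,b)$ satisfying the conclusion of Proposition 4. Let $k=\lceil7/\alpha\rceil$, and take further independent uniform elements $c_1,\dots,c_k$.

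For a nontrivial irreducible $\pi$ of degree $d$, let $P$ be the spectral projection of $\Delta_{\pi(S,b)}$ for $[0,\varepsilon_0]$. Put $\delta=\operatorname{tr}P/d\le d^{-\alpha}$ and
$$Z_\pi=P\,\pi(c_1)\,P\,\pi(c_2)\cdots P\,\pi(c_k)\,P .$$
By Schur's lemma, $\mathbb E_c\,\pi(c)P\pi(c)^{-1}=\delta\cdot1$. Thus $\mathbb E_c\|A\pi(c)P\|_{\rm HS}^2=\delta\|A\|_{\rm HS}^2$ for every fixed operator $A$. Iterating,
$$\mathbb E\|Z_\pi\|_{\rm HS}^2=d\,\delta^{k+1}\le d^{-6}\le Q^{-2N}.$$
By (F2) and Markov's inequality, with probability at least $1-112Q^{-N}$ we have $\|Z_\pi\|\le1/2$ for every nontrivial irreducible $\pi$.

Assume this. Let $\Sigma=(S,b,c_1,\dots,c_k)$, let $f$ be a unit vector of such a $\pi$, and put $\eta=\langle\Delta_{\pi(\Sigma)}f,f\rangle$. Each of the $2k+1$ factors of $Z_\pi$ is a contraction that moves $f$ by at most $\sqrt{\eta/\varepsilon_0}$. Hence
$$\tfrac12\le\|Z_\pi f-f\|\le(2k+1)\sqrt{\eta/\varepsilon_0}.$$

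Together with Propositions 3 and 4, this shows that a uniform $(k+5)$-tuple $\Sigma$ satisfies
$$\Delta_{\pi(\Sigma)}\ge\varepsilon_1:=\frac{\varepsilon_0}{(4k+2)^2}\quad\text{for every nontrivial irreducible }\pi,\tag{5}$$
except with probability at most $(2^NQ)^{-c'}$, where $c'>0$ is absolute.

One more generator controls the bottom of the spectrum. Put $r=k+6$. Both $(g_i)_{i<r}$ and $(g_rg_i)_{i<r}$ are uniform tuples, so we may assume that both satisfy (5). The first gives $\sum_{i\le r}\|\pi(g_i)f-f\|^2\ge\varepsilon_1$ for every unit vector $f$. Since
$$\|\pi(g_rg_i)f-f\|\le\|\pi(g_i)f+f\|+\|\pi(g_r)f+f\|,$$
the second gives $\sum_{i\le r}\|\pi(g_i)f+f\|^2\ge\varepsilon_1/(2r)$. So the norm in Theorem A is at most $1-\varepsilon_1/(4r^2)$.

Every finite simple group of Lie type of sufficiently large rank is a quotient of one of our groups $G$, and the conclusion passes to quotients.

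The remaining groups have rank bounded by an absolute constant. For these we use the main theorem of [BGGT]: two random elements satisfy the norm bound with probability tending to $1$, with a gap depending only on the rank. Adding $r-2$ generators reduces that gap by a factor of at most $r/2$. This proves Theorem A. ∎

## 7. Proof of Theorem B

Now $q$ is fixed, $N$ is large in terms of $q$, $V=\mathbb F_q^N$, and $a,b\in\mathrm{GL}_N(q)$ are independent and uniform. We reveal $a$ completely, so that its powers cost no queries. Let $L=L(q)$ be a constant to be chosen below, and let $\Lambda=\mathbb F_q[z^{\pm1}]$.

Call $a$ *generic* if $|\ker D(a)|\le q^{N/10}$ for every nonzero $D\in\Lambda$ with at most $16$ terms and exponents in $[-3LN,3LN]$.

A uniform $a$ is generic with probability tending to $1$. Indeed, a fixed nonzero vector has a prescribed minimal polynomial of degree $j\le N$ with probability at most $(q^N-q^{j-1})^{-1}\le2q^{-N}$. By the divisor bound, each $D$ has $q^{o(N)}$ monic divisors prime to $z$. So $\mathbb E|\ker D(a)|\le q^{o(N)}$. There are only polynomially many $D$, and Markov's inequality applies.

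Let $F$ be the free group on $\mathsf a,\mathsf b$, and let $\mathcal A=\mathbb F_q[F]$. We use the following result of [EPS, §4.1].

**(F4)** If $1\ne w\in F$ is not a proper power, then the only principal right ideals containing $w-1$ are $\mathcal A$ and $(w-1)\mathcal A$.

**Lemma 5.** *Fix a generic $a$. Let $w=\mathsf a^{k_1}\mathsf b^{e_1}\cdots\mathsf a^{k_p}\mathsf b^{e_p}$ be cyclically reduced and not a proper power, where $1\le p\le N/50$, $e_l=\pm1$ and $|k_l|\le LN$. Then the expected number of nonzero vectors fixed by $w(a,b)$ is at most $1+2q^{-N/2}$.*

*Proof.* Choose a uniform nonzero $v$. Put $y_0=v$, $u_l=y_{l-1}a^{k_l}$ and $y_l=u_lb^{e_l}$, revealing $b$ as we go. A free query has any given answer with probability at most $(q^N-q^p)^{-1}$. This bounds the probability that step $p$ is free and $y_p=v$. It therefore suffices to show that the event
$$\mathcal E=\{\text{step }p\text{ is not free and }y_p=v\}$$
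has probability at most $q^{-3N/2}$.

*Recording relations.* Map the free $\Lambda$-module on $Y_0,\dots,Y_p$ to $V$ by $Y_lz^k\mapsto y_la^k$. We lift the trajectory to this module. Put $\tilde y_0=Y_0$ and $\tilde u_l=\tilde y_{l-1}z^{k_l}$. If step $l$ is free, put $\tilde y_l=Y_l$.

The known domain of $b^{e_l}$ has a basis containing one of $u_j,y_j$ for each earlier free step $j$, and $b^{e_l}$ sends that vector to its partner. If step $l$ is not free, write $u_l$ as an $\mathbb F_q$-combination of this basis. Define:

* $\xi_l$ to be $\tilde u_l$ minus the same combination of the lifts of the basis vectors;
* $\tilde y_l$ to be the same combination of the lifts of their partners.

On $\mathcal E$, also put $\xi_{p+1}=\tilde y_p-Y_0$. Each relation $\xi_l$ maps to zero in $V$. It involves only $Y_0$ and variables of earlier free steps. Moreover:

$(*)$ If step $l-1$ is free and step $l$ is not, then $Y_{l-1}$ has nonzero coefficient in $\xi_l$.

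Indeed, this coefficient is $z^{k_l}$ if $e_l=e_{l-1}$. Otherwise it is $z^{k_l}-\lambda$ for some $\lambda\in\mathbb F_q$, and $k_l\ne0$.

Assume $\mathcal E$, and let $i$ be the first non-free step. Then $2\le i\le p$, and $\xi_i\ne0$ by $(*)$.

*There are two independent relations.* Suppose that all the relations span a module of rank one. Since $\Lambda$ is a principal ideal domain, this module has a single generator $\xi$. Let $w_l$ be the prefix of $w$ ending with $\mathsf b^{e_l}$, with $w_0=1$. Define a linear map $\iota$ to $\mathcal A$ by $\iota(Y_lz^k)=w_l\mathsf a^k$.

The right ideal $I=\iota(\xi)\mathcal A$ annihilates $v$, so it is proper. It contains every $\iota(\xi_l)$, so induction on $l$ gives $\iota(\tilde y_l)\equiv w_l\pmod I$. The relation $\xi_{p+1}$ now gives $w-1\in I$. By (F4), $I=(w-1)\mathcal A$.

Thus the coefficients of $\iota(\xi_i)$ sum to zero on each coset $\langle w\rangle g$. But the cosets $\langle w\rangle w_l\mathsf a^k$, for $0\le l<p$ and $k\in\mathbb Z$, are all distinct. This is because the Schreier graph of $\langle w\rangle$ is a cycle with trees attached, in which these cosets form $p$ disjoint infinite $\mathsf a$-lines. So $\xi_i=0$, a contradiction.

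*Counting.* Let $\xi_j$ be the first relation that is $\Lambda$-independent of $\xi_i$. By $(*)$, the non-free steps before $j$ form a single interval $[i,i']$. Let $E$ be the $\mathbb F_q$-span of all the $Y_l$ and $Y_{l-1}z^{k_l}$, so that $\dim E\le2p+1$.

All lifts used in $\xi_i$ and $\xi_j$ lie in $E$, except possibly $\tilde u_{i'+1}\in Ez^{k_{i'+1}}$. Hence
$$\xi_i\in E,\qquad\xi_j\in E+Ez^k\quad\text{for some }k\in\{k_1,\dots,k_p\}.$$
There are at most $pq^{6p+3}$ such pairs.

Fix an independent pair of this form, involving $t$ of the variables. Its coefficient matrix has a nonzero $2\times2$ minor $D$, with at most $16$ terms and exponents in $[-3LN,3LN]$. Using the adjugate matrix, the two equations have at most $q^{N(t-2)}|\ker D(a)|^2$ solutions in $V^t$. Each solution arises from the choice of $v$ and from free queries with probability at most $(q^N-q^p)^{-t}\le2q^{-Nt}$. Since $a$ is generic,
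$$\Pr(\mathcal E)\le2p\,q^{6p+3}\,q^{-2N+N/5}\le q^{-3N/2}.\qquad∎$$

We now prove Theorem B. Put $n=2\lfloor N/100\rfloor$ and consider the random word
$$\mathsf w=\mathsf b^{e_1}\mathsf a^{k_1}\cdots\mathsf b^{e_n}\mathsf a^{k_n}.$$
All its parameters are independent. The $e_l$ are uniform signs. Each $k_l$ is the position after $L$ steps of the lazy walk on $\mathbb Z$ that moves by each of $\pm1$ with probability $1/16$. Let $\theta$ be the largest atom of this distribution, so that $\theta\to0$ as $L\to\infty$.

Call $\mathsf w$ *exceptional* if it is conjugate into $\langle\mathsf a\rangle$ or is a proper power. We claim that
$$\Pr(\mathsf w\text{ is exceptional})\le n3^n\theta^{n/2}.\tag{6}$$

The cyclic cancellation pattern of the $\mathsf b$-letters is determined by marking each letter as an opening bracket, a closing bracket or a survivor. So there are at most $3^n$ patterns. Fix one with $j$ cancelled pairs. It requires $j$ sums of exponents, over disjoint nonempty index sets, to vanish. If there are survivors, the $n-2j$ exponents between them are sums over further disjoint nonempty sets. For a proper power, once the period is chosen, at least half of these are determined by the others. All the sums are independent and have atoms at most $\theta$. In either exceptional case, at least $n/2$ of them are prescribed. This proves (6).

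Choose $L$ so that the bound (6) is at most $q^{-2N}$ for large $N$. Every non-exceptional $\mathsf w$ is conjugate to a word covered by Lemma 5.

Let $\pi$ be the representation on mean-zero functions on $V\setminus\{0\}$. Its character is the number of nonzero fixed vectors minus one. Form $X$ and $B$ as in Lemma 1 from $S=(\pi(a))$ and $\pi(b)$. For generic $a$,
$$\mathbb E_b\operatorname{tr}(BX)^n=\mathbb E_{\mathsf w}\mathbb E_b\operatorname{tr}\pi(\mathsf w(a,b))\le2q^{-N/2}+q^{-N}.$$
By Lemma 1 the trace $\operatorname{tr}(BX)^n$ is always nonnegative. By the same lemma, it is at least $4^{-n}\ge q^{-N/25}$ if $\Delta_{\pi(a,b)}$ has an eigenvalue at most $1/(100L)$. By Markov's inequality, this has probability tending to zero. Theorem B follows with $\varepsilon(q)=1/(400L)$. ∎
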